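\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
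\newcommand{\one}{\mathbf{1}}

\title{On Fokker--Planck transport with a prescribed stochastic volatility:\\ existence of calibrated local stochastic volatility models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the McKean--Vlasov equation $dX_t=\sigma(t,X_t)\sqrt{V_t/\EE[V_t\,|\,X_t]}\,dW_t$ has a weak solution with the same marginals as the diffusion $dY_t=\sigma(t,Y_t)\,dW_t$, for every positive integrable adapted process $V$. This solves the existence problem for calibrated local stochastic volatility models. The process $V$ may be unbounded, non-Markovian and arbitrarily correlated with $W$. The coefficient $\sigma$ is only Borel, with a mild integrability condition, and in dimension one it may degenerate. The proof rests on compensated compactness for the measure-valued Fokker--Planck equation. As a consequence, dynamic weak transport problems with an elliptic $1$-homogeneous cost have an optimal martingale with any prescribed volatility factor.
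\end{abstract}

\begin{otherlanguage}{french}
\begin{abstract}
Nous établissons l'existence de modèles à volatilité locale et stochastique calibrés, pour tout facteur de volatilité adapté, strictement positif et intégrable, sans hypothèse de régularité sur la volatilité locale. La preuve repose sur un argument de compacité par compensation.
\end{abstract}
\end{otherlanguage}

\noindent\textit{2020 Mathematics Subject Classification:} 35Q84; 60H10; 49Q22; 49J45; 91G20.

\section{Introduction}

\subsection{Statement of the problem}

In the dynamic approach to martingale and weak optimal transport, a transport is a curve of probability measures $\varrho=(\varrho_t)_{t\in[0,1]}$ on $\R^d$, together with a measure $\lambda$ with values in the nonnegative symmetric matrices, such that
\begin{equation}\label{FPE}
\partial_t\varrho=\tr\Big(\frac12\nabla^2\lambda\Big)\quad\text{in }(0,1)\times\R^d. \tag{FPE}
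\end{equation}
Huesmann and Trevisan \cite{HT} minimize $\int f(a)\,d\varrho$ over the solutions with $\lambda=a\varrho$ and given endpoints, for strictly convex $f$. Bulanyi \cite{Bul} considers positively $1$-homogeneous $f$. He treats $\lambda$ as an independent unknown, so that \eqref{FPE} is a linear equation with constant coefficients for the pair $(\varrho,\lambda)$. Under coercivity and growth assumptions he identifies the minimal cost $F(\mu,\nu)$ with a static weak transport cost.

A solution with $\lambda=a\varrho$ and $a=\sigma\sigma^{\mathrm T}$ is realized by the diffusion
\begin{equation}\label{LV}
dY_t=\sigma(t,Y_t)\,dW_t
\end{equation}
(see \cite{Fig,Tre,BRS}). Suppose that we multiply the diffusion matrix by a random factor whose conditional mean, given the current position, is $1$. The equation for the marginals does not change. A strictly convex cost increases, but a $1$-homogeneous cost stays the same. This leads to the question of which random factors can occur. Given a positive adapted process $V$, is there a process $X$ such that
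\begin{equation}\label{LSV}
dX_t=\sqrt{\frac{V_t}{\EE[V_t\,|\,X_t]}}\;\sigma(t,X_t)\,dW_t,\qquad X_t\sim\varrho_t\quad\text{for all }t\in[0,1]\,? \tag{LSV}
\end{equation}

This is the problem of inverting the Markovian projection of Gy\"ongy \cite{Gyo}. For $d=1$ it is the existence problem for calibrated \emph{local stochastic volatility} models \cite{Lip,GHL}. There $\varrho$ is determined by option prices, $\sigma$ is the local volatility of Dupire \cite{Dup}, and $V$ is a variance process chosen by the modeller. Such models are routinely computed with the particle method of Guyon and Henry-Labord\`ere \cite{GHL}, and their existence has been a well-known open problem; see the discussions in \cite{JZ,LSZ}. The obstacle is that $\EE[V_t\,|\,X_t]$ does not depend continuously on the law of $(X_t,V_t)$.

The earlier results known to us are the following. Abergel and Tachet \cite{AT} solved the associated nonlinear PDE for short times in a perturbative regime. Jourdain and Zhou \cite{JZ} proved global existence when $V$ is a jump process with finitely many values, under a condition which restricts their range. Mustapha \cite{Mus} proved strong existence and uniqueness for finitely many values with a small range. Lacker, Shkolnikov and Zhang \cite{LSZ} constructed stationary solutions of a version with a confining drift and independent noises. Djete \cite{Dje} treated nondegenerate diffusion factors under restrictions on the coefficients. In all these works $V$ is bounded above and away from zero, which excludes the Heston and Bergomi factors. Other approaches modify the problem: the conditional expectation is regularized in \cite{BBBS}, and the optimal transport method of \cite{GLW} does not keep the product form of the diffusion coefficient.

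\subsection{Main results}

In Theorem~\ref{thm main} we prove that \eqref{LSV} has a weak solution whenever $(\varrho,a\varrho)$ solves \eqref{FPE},
\[
\int\frac{|a|}{1+|x|^2}\,d\varrho<+\infty,\qquad V>0,\qquad \EE\int_0^1V_t\,dt<+\infty,
\]
and each matrix $a(t,x)$ is either zero or invertible. The last condition is void for $d=1$. There is no smallness, regularity or Markov assumption, and no condition on the correlation between $V$ and $W$. The factor $V$ may also depend on the past of $X$. In particular, every Dupire surface can be calibrated with a Heston, Bergomi or rough Bergomi factor, for all values of the parameters.

In Theorem~\ref{thm transport} we return to the transport problem of \cite{Bul}. If $f$ is infinite on nonzero singular matrices and $F(\mu,\nu)$ is finite, then for every factor $V$
\[
F(\mu,\nu)=\min\Big\{\EE\int_0^1V_t\,f\big(\ell\ell^{\mathrm T}(t,X_t)\big)\,dt\ \Big|\ dX_t=\sqrt{V_t}\,\ell(t,X_t)\,dW_t,\ X_0\sim\mu,\ X_1\sim\nu\Big\}.
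\]
This gives a Strassen theorem with a prescribed stochastic volatility (Remark~\ref{rem Strassen}).

The main step is a compactness theorem for conditional laws (Theorem~\ref{thm compact}), which uses no bound on derivatives. To explain it, suppose that $V$ does not depend on time. Let $\pi=\pi_{t,x}$ be the law of $V$ given $X_t=x$, and let $\widehat\pi$ be the probability measure proportional to $v\,\pi(dv)$. For each bounded $g$, the pair $(\pi(g)\varrho,\widehat\pi(g)\lambda)$ solves \eqref{FPE} again. The symbol of $\partial_t$ is imaginary and that of a second order operator is real, and this makes the product $\pi(g)\widehat\pi(g)$ weakly continuous (Lemma~\ref{lem product}). On the other hand, a random measure $\pi$ for which $\pi(g)$ and $\widehat\pi(g)$ are uncorrelated for every $g$ is deterministic (Lemma~\ref{lem rigid}). So $\pi$ cannot oscillate along a sequence of solutions.

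This scheme is the compensated compactness method of Murat and Tartar \cite{Tar}, whose parabolic versions are developed in \cite{Pan,AL}. The new points are the rigidity lemma and the application of the method to \eqref{LSV}. We do not prove uniqueness.

\subsection{Structure of the paper}

Section~\ref{sec prelim} contains the assumptions, the notion of solution and the results that we quote. In Section~\ref{sec compact} we prove the compactness theorem. In Section~\ref{sec exist} we apply it twice, first to solve \eqref{LSV} for factors with finitely many values and then to pass to general factors, and we give examples. Section~\ref{sec transport} treats the transport problem.

\section{Preliminaries}\label{sec prelim}

\subsection{Conventions and Notation}

We put $Q=(0,1)\times\R^d$. The Lebesgue measure on $\R^{1+d}$ is $\Leb$, and $B_R$ is the open ball of radius $R$ about the origin of $\R^d$. The symbols $S_d\supset S_d^+\supset S_d^{++}$ stand for the symmetric, nonnegative definite and positive definite $d\times d$ matrices. We write $A:B=\tr(A^{\mathrm T}B)$, $|A|^2=A:A$ and $\tr(\nabla^2\lambda)=\sum_{j,k}\partial_{jk}\lambda_{jk}$. The total variation of a measure $\lambda$ is $|\lambda|$. Weak$*$ convergence is denoted by $\wto$.

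For a probability measure $\pi$ on $(0,\infty)$ we write $\pi(g)=\int g\,d\pi$ and $[\pi]=\int v\,d\pi(v)$. If $[\pi]$ is finite, we put
\[
\widehat\pi(dv)=\frac{v\,\pi(dv)}{[\pi]}.
\]
Random variables $\zeta^n$, each defined under its own probability $\bP^n$, are called uniformly integrable if $\sup_n\bE^n[|\zeta^n|\one_{|\zeta^n|>M}]\to0$ as $M\to\infty$.

\subsection{The Fokker--Planck equation}\label{sec FPE}

Let $(\varrho_t)_{t\in[0,1]}$ be a narrowly continuous curve of probability measures on $\R^d$, and let $\varrho=\varrho_t(dx)\,dt$. Let $\sigma:Q\to\R^{d\times d}$ be Borel, $a=\sigma\sigma^{\mathrm T}$ and $\lambda=a\varrho$. We assume the following.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $\int|a|(1+|x|^2)^{-1}\,d\varrho<+\infty$, and \eqref{FPE} holds in the sense of distributions.
\item\label{H2} For each $(t,x)\in Q$, the matrix $a(t,x)$ is zero or invertible.
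\end{enumerate}
We shall use two known results. The first is the superposition principle of Figalli and Trevisan, in the form of \cite[Theorem~1.1]{BRS}. The second is due to Bogachev, Krylov and R\"ockner; see \cite[Theorem~6.3.1]{BKRS}.

\begin{theorem}\label{thm super}
Under \ref{H1}, equation \eqref{LV} has a weak solution with $Y_t\sim\varrho_t$ for all $t\in[0,1]$.
\end{theorem}

\begin{theorem}\label{thm density}
Under \ref{H1}, the measure $(\det a)^{1/(d+1)}\varrho$ is absolutely continuous with respect to $\Leb$.
\end{theorem}

Let $p$ be the density of the absolutely continuous part of $\varrho$, and let
\[
D=\{(t,x)\in Q\mid a(t,x)\neq0\}.
\]
By \ref{H2} and Theorem~\ref{thm density}, $\one_D\varrho=\one_Dp\Leb$ and $\lambda=ap\Leb$. Changing $\sigma$ on a $\varrho$-null set does not affect \eqref{LSV}, so we may assume that $p>0$ on $D$. Then $\varrho$ and $\Leb$ have the same null sets in $D$, and they define the same weak$*$ convergence in $L^\infty(D)$. Outside $D$ the measure $\varrho$ may be singular.

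\subsection{Volatility factors and weak solutions}

We fix a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP_0)$ satisfying the usual conditions. It carries a $d$-dimensional $(\mathcal F_t)$-Brownian motion $W$ and an $\mathcal F_0$-measurable random variable $\xi$ with law $\varrho_0$. Let $\XX=C([0,1],\R^d)$, with canonical process $X$ and canonical filtration $(\mathcal X_t)$.

\begin{defn}\label{def factor}
A \emph{factor} is a process $V:[0,1]\times\Omega\times\XX\to(0,\infty)$, progressively measurable for $(\mathcal F_t\otimes\mathcal X_t)$, with the following properties. Each function $V_t(\omega,\cdot)$ is continuous on $\XX$, and there are measurable processes $\underline V,\overline V$ on $\Omega$ such that
\[
0<\underline V\le V\le\overline V,\qquad \EE_0\int_0^1\overline V_t\,dt<+\infty .
\]
\end{defn}

The main example is a positive progressively measurable process on $\Omega$ with $\EE_0\int_0^1V_t\,dt<+\infty$. In that case $\underline V=\overline V=V$.

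An \emph{extension} is a probability measure $\PP(d\omega,d\mathrm x)=\PP_0(d\omega)K(\omega,d\mathrm x)$ on $\Omega\times\XX$ such that $K(\cdot,B)$ is $\mathcal F_t$-measurable whenever $B\in\mathcal X_t$. Under an extension, every $(\mathcal F_t)$-martingale is a martingale for the usual augmentation $(\mathcal G_t)$ of $(\mathcal F_t\otimes\mathcal X_t)$. In particular $W$ is a $(\mathcal G_t)$-Brownian motion, and the processes given on $\Omega$ keep their dynamics.

If the laws of $X$ under extensions $\PP^n$ are tight, then a subsequence converges \emph{stably} \cite{JM,CRV}. This means that there is $\PP=\PP_0(d\omega)K(\omega,d\mathrm x)$ such that
\begin{equation}\label{stable}
\EE^n[\Psi]\to\EE[\Psi]
\end{equation}
for each measurable $\Psi(\omega,\mathrm x)$ which is continuous in $\mathrm x$ and dominated by a $\PP_0$-integrable function of $\omega$. The limit is again an extension, because $\mathcal F_t$-measurability is preserved by weak limits in $L^2(\PP_0)$.

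\begin{defn}\label{def sol}
A \emph{weak solution} of \eqref{LSV} is an extension under which $X_t\sim\varrho_t$ for all $t$ and
\[
X_t=\xi+\int_0^t\sqrt{\frac{V_s}{m(s,X_s)}}\;\sigma(s,X_s)\,dW_s,\qquad t\in[0,1],
\]
where $m:Q\to(0,\infty)$ is a Borel function with $m(t,X_t)=\EE[V_t\,|\,X_t]$ for a.e.\ $t$.
\end{defn}

\section{Compactness of conditional laws}\label{sec compact}

In this section and the next one, \ref{H1} and \ref{H2} are in force.

\subsection{A weakly continuous product}

\begin{defn}
Let $E\subset D$ be a Borel set. Two bounded sequences $(r^n)$, $(z^n)$ in $L^\infty(E)$ are \emph{uncorrelated on $E$} if $r^nz^n\wto rz$ along every subsequence for which $r^n\wto r$ and $z^n\wto z$.
\end{defn}

\begin{rem}\label{rem approx}
This property is preserved by approximation. Suppose that $(r_j^n)_n$ and $(z_j^n)_n$ are uncorrelated on $E$ for each $j$, that $r^n,z^n,r^n_j,z^n_j$ are bounded by $1$, and that
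\[
\eps_j=\limsup_{n\to\infty}\int_E\big(|r^n-r^n_j|+|z^n-z^n_j|\big)\,d\varrho\longrightarrow0\quad\text{as }j\to\infty.
\]
Along a subsequence on which all the sequences and products converge, we have $\int_E|\lim(r^nz^n)-rz|\,d\varrho\le2\eps_j$. Hence $(r^n)$ and $(z^n)$ are uncorrelated on $E$.
\end{rem}

\begin{lemma}\label{lem product}
Let $J\subset(0,1)$ be an open interval and $U=J\times\R^d$. Let $\varrho^n$, $\lambda^n$ be Radon measures on $U$ such that
\begin{equation}\label{close}
\limsup_{n\to\infty}\big(|\varrho^n-c\Leb|+|\lambda^n-A\Leb|\big)(\mathcal K)\le\big(|\varrho-c\Leb|+|\lambda-A\Leb|\big)(\mathcal K)
\end{equation}
for all $c\in\R$, $A\in S_d$ and compact $\mathcal K\subset U$. Let $r^n,z^n:U\to[-1,1]$ be Borel functions with
\begin{equation}\label{weighted}
\partial_t(r^n\varrho^n)=\tr\Big(\frac12\nabla^2(z^n\lambda^n)\Big)\quad\text{in }J\times B_n .
\end{equation}
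Then $(r^n)$ and $(z^n)$ are uncorrelated on $D\cap U$.
\end{lemma}

\begin{proof}
Passing to a subsequence, let $r^n\wto r$, $z^n\wto z$ and $(r^n-r)(z^n-z)\wto\kappa$ in $L^\infty(U,\Leb)$. We have to show that $\kappa=0$ a.e.\ in $D\cap U$.

\emph{Step 1. Freezing the coefficients.} For $y_0=(t_0,x_0)$ let $C_\eps=\{|t-t_0|\le\eps^2,\ |x-x_0|\le\eps\}$. These are the balls of a metric for which $\Leb$ is doubling, so the differentiation theorem applies to them. Thus for a.e.\ $y_0\in D\cap U$, with $p_0=p(y_0)>0$ and $A_0=p_0a(y_0)\in S_d^{++}$,
\[
\delta(\eps):=\eps^{-d-2}\big(|\varrho-p_0\Leb|+|\lambda-A_0\Leb|\big)(C_\eps)\to0,\qquad
\eps^{-d-2}\int_{C_\eps}|\kappa-\kappa(y_0)|\,d\Leb\to0 .
\]
Fix such a point, a number $\delta\in(0,1)$, and a small $\eps$ with $\delta(\eps)<\delta$. Below, $C$ denotes constants which depend only on $d$, $p_0$ and $A_0$.

We map $C_\eps$ onto the closure of $O=(-1,1)\times B_1$ by a parabolic change of variables, divide the image measures by $\eps^{d+2}$, and keep the notation. Equation \eqref{weighted} is unchanged. With $L=\frac12A_0:\nabla^2$ it reads
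\[
p_0\partial_tr^n-Lz^n=-\partial_t\big(r^n(\varrho^n-p_0\Leb)\big)+\tr\Big(\frac12\nabla^2\big(z^n(\lambda^n-A_0\Leb)\big)\Big)\quad\text{in }O .
\]
By \eqref{close}, the two measures differentiated on the right have total mass at most $\delta$ for large $n$. Along a further subsequence they converge weakly$*$ in $O$.

Fix a nonzero $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$, and put $u^n=\chi(r^n-r)$ and $v^n=\chi(z^n-z)$. Subtracting the limit equation and multiplying by $\chi$, we obtain
\begin{equation}\label{cutoff}
p_0\partial_tu^n+(1-L)v^n=\partial_te^n+\tr(\nabla^2E^n)+g^n+\dive_xh^n\quad\text{in }\R^{1+d}.
\end{equation}
Here $e^n,E^n,g^n,h^n$ are measures supported in the support of $\chi$, and $(|e^n|+|E^n|)(O)\le2\delta$ for large $n$. The measures $g^n$ and $h^n$ collect the term $v^n$ and the terms containing derivatives of $\chi$. They have bounded mass and tend to $0$ weakly$*$.

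\emph{Step 2. The right-hand side is small.} Let $\Gamma$ be the fundamental solution of $p_0\partial_t+1-L$. It is a Gaussian kernel multiplied by $p_0^{-1}e^{-t/p_0}\one_{t>0}$, so $\Gamma$ and $\nabla_x\Gamma$ belong to $L^1(\R^{1+d})$. By the parabolic Calder\'on--Zygmund theorem \cite{FR}, convolution with $\partial_t\Gamma$ or $\partial_{jk}\Gamma$ is bounded on $L^q$ for $1<q<\infty$ and is of weak type $(1,1)$. Put
\[
w^n=\Gamma*\big(p_0\partial_tu^n+(1-L)v^n\big).
\]
The functions $u^n$ and $v^n$ are bounded by $2$ and supported in $O$. Hence $\|w^n\|_{L^q}\le C$ for $q\in\{3/2,2,4\}$.

The function $w^n_1=\Gamma*(g^n+\dive_xh^n)$ tends to $0$ in $L^1$, as one sees by approximating $\Gamma$ and $\nabla_x\Gamma$ in $L^1$ with continuous compactly supported functions. By \eqref{cutoff}, the locally integrable function $w^n-w_1^n$ equals $\Gamma*(\partial_te^n+\tr(\nabla^2E^n))$. We apply the weak type inequality to mollifications of $e^n$ and $E^n$ and use Fatou's lemma. This gives $\Leb(|w^n-w^n_1|>s)\le C\delta/s$ for all $s>0$ and large $n$. Therefore $\limsup_n\Leb(|w^n|>2s)\le C\delta/s$. Since
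\[
\int|w^n|^2\,d\Leb\le(2s)^{1/2}\int|w^n|^{3/2}\,d\Leb+\|w^n\|_{L^4}^2\,\Leb(|w^n|>2s)^{1/2},
\]
the choice $s=\delta^{1/2}$ yields
\begin{equation}\label{wsmall}
\limsup_{n\to\infty}\|w^n\|_{L^2}\le C\delta^{1/8}.
\end{equation}

\emph{Step 3. Orthogonality.} Let $\mathfrak F$ be the Fourier transform, with dual variables $(\tau,\eta)$. Put $\alpha=p_0\tau$ and $\beta=1+\frac12A_0\eta\cdot\eta$. Then $(i\alpha+\beta)\mathfrak Fw^n=i\alpha\mathfrak Fu^n+\beta\mathfrak Fv^n$, and so
\[
\mathfrak F(u^n-w^n)=\beta\,\frac{\mathfrak F(u^n-v^n)}{i\alpha+\beta},\qquad
\mathfrak F(v^n-w^n)=-i\alpha\,\frac{\mathfrak F(u^n-v^n)}{i\alpha+\beta}.
\]
The product of the first expression and the conjugate of the second is purely imaginary. The functions $u^n,v^n,w^n$ are real, so Plancherel's theorem gives $\int(u^n-w^n)(v^n-w^n)\,d\Leb=0$. By \eqref{wsmall},
\[
\Big|\int\chi^2\kappa\,d\Leb\Big|=\lim_{n\to\infty}\Big|\int u^nv^n\,d\Leb\Big|\le C\delta^{1/8}.
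\]
Here $\kappa$ is the rescaled function, which tends to $\kappa(y_0)$ in $L^1(O)$ as $\eps\to0$. Letting $\eps\to0$ and then $\delta\to0$, we find $\kappa(y_0)=0$.
\end{proof}

\subsection{Rigidity and strong convergence}

\begin{lemma}\label{lem rigid}
Let $\pi$ be a random probability measure on $(0,\infty)$ with $[\pi]<+\infty$ almost surely. Assume that
\begin{equation}\label{uncorr}
\EE\big[\pi(g)\,\widehat\pi(g)\big]=\EE[\pi(g)]\;\EE[\widehat\pi(g)]\qquad\text{for all }g\in C_c(0,\infty).
\end{equation}
Then $\pi$ is almost surely constant.
\end{lemma}

\begin{proof}
Put $\theta=1/[\pi]>0$ and $\overline\pi=\EE[\pi]$. The probability measure $\EE[\widehat\pi](dv)=v\,\EE[\theta\pi](dv)$ is absolutely continuous with respect to $\overline\pi$. Hence there is a Borel function $k:(0,\infty)\to[0,\infty)$ such that
\[
\EE[\theta\pi]=k\,\overline\pi,\qquad\int vk(v)\,d\overline\pi(v)=1 .
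\]
Polarizing \eqref{uncorr}, we get the equality of finite measures
\[
\EE[\widehat\pi\otimes\pi+\pi\otimes\widehat\pi]=\EE[\widehat\pi]\otimes\overline\pi+\overline\pi\otimes\EE[\widehat\pi].
\]
In the variables $(v,w)$ the left-hand side is $(v+w)\,\EE[\theta\,\pi\otimes\pi]$. Therefore
\begin{equation}\label{second}
\EE[\theta\,\pi\otimes\pi](dv,dw)=\frac{vk(v)+wk(w)}{v+w}\;\overline\pi(dv)\,\overline\pi(dw).
\end{equation}
Since $\pi$ has mass $1$, the first marginal of the left-hand side is $k\overline\pi$. Comparing with the first marginal of the right-hand side, we find
\[
\int\frac{w}{v+w}\,\big(k(v)-k(w)\big)\,d\overline\pi(w)=0\qquad\text{for }\overline\pi\text{-a.e. }v .
\]
We multiply by $v\arctan k(v)$ and integrate in $v$. The double integral converges absolutely, because $vw/(v+w)\le\min\{v,w\}$. After symmetrization it becomes
\[
\iint\frac{vw}{v+w}\,\big(k(v)-k(w)\big)\big(\arctan k(v)-\arctan k(w)\big)\,d\overline\pi(v)\,d\overline\pi(w)=0 .
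\]
So $k$ is $\overline\pi$-a.e.\ equal to a constant $k_0$. It follows that $\EE[\theta\pi]=k_0\overline\pi$ and $\EE[\theta]=k_0$, and \eqref{second} gives $\EE[\theta\,\pi\otimes\pi]=k_0\,\overline\pi\otimes\overline\pi$. Consequently
\[
\EE\big[\theta\,(\pi(g)-\overline\pi(g))^2\big]=0\qquad\text{for all }g\in C_c(0,\infty).
\]
As $\theta>0$, we conclude that $\pi=\overline\pi$ almost surely.
\end{proof}

Let $\mathcal Y$ be the set of probability measures on $(0,\infty)$ with finite mean. It is a Polish space for narrow convergence together with convergence of the means. For $g\in C_c(0,\infty)$, the functions $\pi\mapsto\pi(g)$ and $\pi\mapsto\widehat\pi(g)$ are continuous on $\mathcal Y$ and bounded by $\sup|g|$.

\begin{theorem}\label{thm compact}
Let $\pi^n:D\to\mathcal Y$ be Borel maps such that
\begin{equation}\label{tight}
\lim_{\eps\to0}\ \sup_n\int_D\pi^n(\Theta_\eps)\,d\varrho=0,\qquad\text{where }\Theta_\eps(v)=(1+v)\one_{\{v<\eps\text{ or }v>1/\eps\}} .
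\end{equation}
Assume that $(\pi^n(g))$ and $(\widehat\pi^n(g))$ are uncorrelated on $D$ for each $g\in C_c(0,\infty)$. Then a subsequence of $(\pi^n)$ converges in $\mathcal Y$ almost everywhere on $D$.
\end{theorem}

\begin{proof}
Choose $\eps_j\to0$ so that the supremum in \eqref{tight} is at most $2^{-j}$ for $\eps=\eps_j$, and put $\Theta=\sum_j\Theta_{\eps_j}$. The function $\pi\mapsto\pi(\Theta)$ has compact sublevel sets in $\mathcal Y$, and $\int_D\pi^n(\Theta)\,d\varrho\le1$. By the compactness theorem for Young measures \cite{CRV}, there are a subsequence and probability measures $(N_y)_{y\in D}$ on $\mathcal Y$ such that
\[
\Psi(\pi^n)\wto\Big(y\mapsto\int_{\mathcal Y}\Psi\,dN_y\Big)\quad\text{in }L^\infty(D)\qquad\text{for all }\Psi\in C_b(\mathcal Y).
\]
Take for $\Psi$ the functions $\pi(g)$, $\widehat\pi(g)$ and their product, with $g$ in a countable uniformly dense subset of $C_c(0,\infty)$. By assumption, for a.e.\ $y$ a random measure with law $N_y$ satisfies \eqref{uncorr} for these $g$, and then for all $g$. By Lemma~\ref{lem rigid}, $N_y$ is a Dirac mass. A sequence which generates a Dirac Young measure converges in measure, so a further subsequence converges almost everywhere.
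\end{proof}

\section{Existence of calibrated models}\label{sec exist}

\subsection{A cross-diffusion system}

If $V$ is constant in time and takes finitely many values, the joint law of $(X_t,V)$ should solve the following system.

\begin{prop}\label{prop system}
Let $0\le s_0<s_1\le1$, let $v_1,\dots,v_N$ be distinct positive numbers, and let $\mu_1,\dots,\mu_N$ be nonnegative measures with sum $\varrho_{s_0}$. Then there are Borel functions $r_i\ge0$ on $(s_0,s_1)\times\R^d$ with $\sum_ir_i=1$ such that, with $m=\sum_iv_ir_i$,
\begin{equation}\label{system}
\int_{(s_0,s_1)\times\R^d}\Big(\partial_t\varphi+\frac{v_i}{2m}\,a:\nabla^2\varphi\Big)\,r_i\,d\varrho+\int_{\R^d}\varphi(s_0,\cdot)\,d\mu_i=0
\end{equation}
for all $i$ and all $\varphi\in C_c^\infty([s_0,s_1)\times\R^d)$.
\end{prop}

\begin{proof}
By an affine change of time we may assume that $s_0=0$ and $s_1=1$. We use a pseudo-parabolic approximation of the type studied in \cite{NP}, arranged so that the sum of the unknowns is known exactly.

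\emph{Step 1. Smoothing the data.} For $t<0$ put $\varrho_t=\varrho_0$ and $\lambda=0$. Then \eqref{FPE} holds in $(-\infty,1)\times\R^d$. For $n\ge2$ let $\vartheta_n(t)$ and $\eta_n(x)$ be mollifiers with compact supports in $(0,1/n)$ and $B_{1/n}$. Define on $[0,1]\times\R^d$
\[
\varrho^n=\varrho*(\vartheta_n\eta_n)+\frac1n,\qquad\lambda^n=\lambda*(\vartheta_n\eta_n)+\frac{I_d}n,\qquad\mu_i^n=\mu_i*\eta_n+\frac1{nN}.
\]
These functions are smooth, $\varrho^n>0$, $\lambda^n\in S_d^{++}$ and $\sum_i\mu_i^n=\varrho^n(0,\cdot)$. The pair $(\varrho^n,\lambda^n)$ satisfies \eqref{FPE} and \eqref{close}. Choose $h=h_n\in(0,1/n)$ such that
\begin{equation}\label{hsmall}
h|\partial_t\varrho^n|\le\varrho^n/n\quad\text{on }[0,1]\times\overline B_n,
\end{equation}
and put $b=\varrho^n+h\partial_t\varrho^n$. This function is positive on $[0,1]\times\overline B_n$.

\emph{Step 2. The approximate problem.} For $t\in[0,1]$ and $u\in C(\overline B_n)$, consider the Dirichlet problem
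\begin{equation}\label{resolvent}
bz-h\tr\Big(\frac12\nabla^2(z\lambda^n)\Big)=u\ \text{ in }B_n,\qquad z=\frac1N\ \text{ on }\partial B_n,
\end{equation}
with the coefficients taken at time $t$. By \eqref{FPE}, the left-hand side of the equation is
\[
\varrho^nz-h\dive\lambda^n\cdot\nabla z-\frac h2\lambda^n:\nabla^2z .
\]
This operator is uniformly elliptic and has a positive zero order coefficient. By the $W^{2,q}$ theory and the maximum principle \cite[Chapter~9]{GT}, there is a unique solution $z=R_tu$, which belongs to $W^{2,q}(B_n)$ for all $q<\infty$. The map $R_t$ on $C(\overline B_n)$ is affine, Lipschitz uniformly in $t$, and continuous in $t$. Moreover $R_tu\ge0$ if $u\ge0$, and $R_t(\varrho^n/N)=1/N$.

Define $\Phi:\R^N\to[0,\infty)^N$ by
\[
\Phi_i(\rho)=v_i\rho_i^+\,\frac{\sum_j\rho_j^+}{\sum_jv_j\rho_j^+},
\]
with the value $0$ when the denominator vanishes. On $[0,\infty)^N$ this map is $1$-homogeneous and smooth away from $0$. Hence it is Lipschitz on $\R^N$. The ordinary differential equation
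\begin{equation}\label{ode}
h\,\partial_t\rho_i=b\,R_t\big(\Phi_i(\rho)\big)-\Phi_i(\rho),\qquad\rho_i(0)=\mu_i^n,
\end{equation}
therefore has a unique solution in $C^1([0,1],C(\overline B_n)^N)$.

Where $\rho_i\le0$ we have $\Phi_i(\rho)=0$ and so $\partial_t\rho_i\ge0$. Thus $\rho_i\ge0$ everywhere, and $\sum_i\Phi_i(\rho)=\sum_i\rho_i$. Since $R_t$ is affine, the sum $S=\sum_i\rho_i$ solves $h\partial_tS=bNR_t(S/N)-S$. The function $\varrho^n$ solves the same equation with the same initial value, so $S=\varrho^n$. On $[0,1]\times\overline B_n$ put
\[
r_i^n=\frac{\rho_i}{\varrho^n},\qquad z_i^n=R_t\big(\Phi_i(\rho)\big).
\]
Extend both by $1/N$ for $x\notin\overline B_n$, and let $q^n_i=\Phi_i(r^n)$. Each of $r^n,z^n,q^n$ is a probability vector at every point. From \eqref{resolvent} and \eqref{ode},
\begin{equation}\label{approxFPE}
\partial_t(r_i^n\varrho^n)=\tr\Big(\frac12\nabla^2(z_i^n\lambda^n)\Big)\quad\text{in }(0,1)\times B_n .
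\end{equation}
Dividing \eqref{ode} by $\varrho^n$ and using \eqref{hsmall}, we also get
\begin{equation}\label{lag}
\big|z_i^n-q_i^n-h_n\partial_tr_i^n\big|=\frac{h_n|\partial_t\varrho^n|}{\varrho^n}\,|z^n_i-r^n_i|\le\frac1n\quad\text{in }(0,1)\times B_n .
\end{equation}

\emph{Step 3. Strong convergence.} Let $\pi^n=\sum_ir_i^n\delta_{v_i}$, so that $\widehat\pi^n=\sum_iq_i^n\delta_{v_i}$. Fix $g\in C_c(0,\infty)$ with $|g|\le1$, and put $z^n_g=\sum_ig(v_i)z_i^n$. By \eqref{approxFPE} and Lemma~\ref{lem product}, $(\pi^n(g))$ and $(z_g^n)$ are uncorrelated on $D$. By \eqref{lag}, in $(0,1)\times B_n$,
\[
z_g^n-\widehat\pi^n(g)=h_n\partial_t\pi^n(g)+O(1/n),\qquad
\pi^n(g)\big(z_g^n-\widehat\pi^n(g)\big)=\frac{h_n}2\,\partial_t\big(\pi^n(g)^2\big)+O(1/n).
\]
The left-hand sides are bounded and the right-hand sides tend to $0$ in the sense of distributions. So both left-hand sides tend to $0$ weakly$*$, and $(\pi^n(g))$ and $(\widehat\pi^n(g))$ are uncorrelated on $D$. Condition \eqref{tight} is trivial here. By Theorem~\ref{thm compact}, along a subsequence, $r^n$ converges a.e.\ on $D$ to a probability vector $r^*$. Then $z_i^n\wto\Phi_i(r^*)$ in $L^\infty(D)$.

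\emph{Step 4. The limit.} We have $\lambda^n\to ap$ in $L^1((0,1)\times B_R)$ for every $R$, and $a=0$ outside $D$. Hence $z_i^n\lambda^n\wto\Phi_i(r^*)\lambda$. Along a subsequence, the measures $r^n_i\varrho^n$ converge weakly$*$ on $[0,1)\times\R^d$, and their limits add up to $\varrho$. We write the limits as $r_i\varrho$ with $r_i\ge0$ and $\sum_ir_i=1$.

Since $\varrho^n\ge(\one_Dp)*(\vartheta_n\eta_n)$, and the latter tends to $\one_Dp$ in $L^1$, we have $r_i\ge r_i^*$ a.e.\ on $D$. Both vectors have sum $1$, so $r=r^*$ a.e.\ on $D$. Thus $\Phi_i(r^*)\lambda=(v_i/m)\,a\,r_i\varrho$. Testing \eqref{approxFPE} with $\varphi$ and letting $n\to\infty$ gives \eqref{system}.
\end{proof}

\subsection{Step processes}

Definition~\ref{def sol} also makes sense for the processes in the next statement, which need not be continuous on $\XX$.

\begin{prop}\label{prop step}
Let $0=t_0<\dots<t_M=1$. Assume that, on each interval $(t_k,t_{k+1}]$, the process $V$ is equal to an $\mathcal F_{t_k}\otimes\mathcal X_{t_k}$-measurable random variable $U_k$ with values in a finite set $\{v_1,\dots,v_N\}\subset(0,\infty)$. Then \eqref{LSV} has a weak solution.
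\end{prop}

\begin{proof}
We start from $X_0=\xi$ and proceed by induction. Suppose that a weak solution has been constructed on $[0,t_k]$. Apply Proposition~\ref{prop system} on $(t_k,t_{k+1})$ with
\[
\mu_i=\PP(X_{t_k}\in\cdot\,,\ U_k=v_i).
\]
The measures $r_i(t,\cdot)\varrho_t\le\varrho_t$ are tight. By \eqref{system}, they agree for a.e.\ $t$ with a narrowly continuous curve $(\rho_{i,t})_{t\in[t_k,t_{k+1}]}$ which starts at $\mu_i$. By continuity, $\sum_i\rho_{i,t}=\varrho_t$ for all $t$. The function $v_i/m$ is bounded. Testing \eqref{system} with cutoff functions of $x/R$ and using \ref{H1}, we see that $\rho_{i,t}$ has constant mass. We discard the indices with $\mu_i=0$. By Theorem~\ref{thm super}, there is a weak solution $(Y^i,W^i)$ of
\begin{equation}\label{labelSDE}
dY^i_t=\sqrt{\frac{v_i}{m(t,Y^i_t)}}\;\sigma(t,Y_t^i)\,dW^i_t,\qquad Y_t^i\sim\frac{\rho_{i,t}}{\mu_i(\R^d)},\qquad t\in[t_k,t_{k+1}],
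\end{equation}
with $W^i_{t_k}=0$.

Let $K_i(y,w;\cdot)$ be the conditional law of $Y^i$ given $(Y^i_{t_k},W^i)=(y,w)$. The increments of $W^i$ after time $t$ are independent of the past. So the restriction of $K_i(y,w;\cdot)$ to events up to time $t$ depends, almost surely, only on $y$ and $w|_{[t_k,t]}$.

On the event $\{U_k=v_i\}$ we continue $X$ to $[t_k,t_{k+1}]$ with the kernel $K_i(X_{t_k},W-W_{t_k};\cdot)$. By the induction hypothesis, the increments of $W$ after $t_k$ are independent of $(X_{t_k},U_k)$. Hence, conditionally on $U_k=v_i$, the pair $(X,W-W_{t_k})$ on $[t_k,t_{k+1}]$ has the law of $(Y^i,W^i)$. The property of $K_i$ noted above shows that we have constructed an extension up to time $t_{k+1}$. The validity of the equation in \eqref{labelSDE} depends only on the joint law, so $(X,W)$ satisfies it on $\{U_k=v_i\}$. Finally, $\PP(X_t\in\cdot\,,U_k=v_i)=\rho_{i,t}$. Therefore $X_t\sim\varrho_t$ for all $t$, and $\EE[V_t\,|\,X_t]=m(t,X_t)$ for a.e.\ $t$.
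\end{proof}

\subsection{General factors}

\begin{theorem}\label{thm main}
Let \ref{H1} and \ref{H2} hold, and let $V$ be a factor. Then \eqref{LSV} has a weak solution.
\end{theorem}

\begin{proof}
For $u\in L^1(0,1)$ define the delayed average $S_nu$ by
\[
S_nu=0\ \text{ on }\Big[0,\frac1n\Big],\qquad S_nu=n\int_{(k-1)/n}^{k/n}u(s)\,ds\ \text{ on }\Big(\frac kn,\frac{k+1}n\Big],\quad1\le k<n .
\]
The operators $S_n$ are positive contractions of $L^1(0,1)$ and converge strongly to the identity. Hence they converge uniformly on compact sets. Put
\[
V^n=\min\Big\{n,\ \frac{\lfloor nS_nV\rfloor+1}{n}\Big\}.
\]
By Proposition~\ref{prop step}, \eqref{LSV} with $V^n$ in place of $V$ has a weak solution $\PP^n$, with conditional mean $m^n$. We write $\bP^n=dt\otimes\PP^n$, with expectation $\bE^n$. Under $\bP^n$ the pair $(t,X_t)$ has law $\varrho$, and
\[
Z^n_t=\frac{V^n_t}{m^n(t,X_t)}\qquad\text{satisfies}\qquad\bE^n[Z^n\,|\,t,X_t]=1 .
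\]

\emph{Step 1. Uniform integrability.} We have $V^n\ge1/n$ and $\min\{n,S_n\underline V\}\le V^n\le S_n\overline V+1/n$. Also $S_n\underline V\to\underline V>0$ and $S_n\overline V\to\overline V$ in $L^1(dt\otimes\PP_0)$. Therefore
\begin{equation}\label{uiV}
(V^n)\text{ is uniformly integrable},\qquad\lim_{\eps\to0}\sup_n\bP^n(V^n\le\eps)=0 .
\end{equation}
In particular $(m^n)$ is uniformly integrable with respect to $\varrho$. Since $\bE^n[V^n\one_{m^n\le\eps}]\le\eps$, Markov's inequality gives
\begin{equation}\label{mlow}
\sup_n\varrho(m^n\le\eps)\le\sup_n\bP^n(V^n\le\sqrt\eps)+\sqrt\eps\longrightarrow0\quad\text{as }\eps\to0 .
\end{equation}
Let $0\le w\in L^1(\varrho)$ and $E=\{m^n\le\eps\}\cup\{w\ge1/\eps\}$. Then $\bE^n[(w\one_E)(t,X_t)Z^n]=\int_Ew\,d\varrho$, and by \eqref{mlow} this tends to $0$ with $\eps$, uniformly in $n$. When $(t,X_t)\notin E$ we have $w(t,X_t)Z^n\le\eps^{-2}V^n$. Thus
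\begin{equation}\label{uiZ}
\big(w(t,X_t)Z^n_t\big)_n\text{ is uniformly integrable for each }w\in L^1(\varrho).
\end{equation}

\emph{Step 2. Tightness.} Under $\PP^n$ we have $d\langle X\rangle_t=Z^n_ta(t,X_t)\,dt$. By \ref{H1} and \eqref{uiZ}, the processes $\zeta^n_t=Z^n_t|a(t,X_t)|/(1+|X_t|^2)$ are uniformly integrable. By It\^o's formula, the drift and the rate of quadratic variation of $\log(1+|X_t|^2)$ are bounded by a dimensional constant times $\zeta^n_t$. Doob's inequality then gives
\begin{equation}\label{supX}
\lim_{R\to\infty}\sup_n\PP^n\Big(\sup_t|X_t|\ge R\Big)=0 .
\end{equation}
For every $M$ we have $\sup_{0\le t-s\le\delta}\int_s^t\zeta^n\le M\delta+\int_0^1\zeta^n\one_{\zeta^n>M}$. Together with \eqref{supX}, this shows that the laws of $\tr\langle X\rangle$ are tight in $C([0,1])$. A sequence of continuous local martingales with tight initial values and tight quadratic variations is tight \cite[Theorem~VI.4.13]{JS}. So a subsequence of $(\PP^n)$ converges stably to an extension $\PP$. Under $\PP$ we have $X_0=\xi$ and $X_t\sim\varrho_t$ for all $t$.

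For a.e.\ $\omega$, the map $\mathrm x\mapsto V(\omega,\mathrm x)$ is continuous from $\XX$ to $L^1(0,1)$, by dominated convergence. Hence $\|S_jV-V\|_{L^1(0,1)}\to0$ uniformly on compact subsets of $\XX$. This norm is at most $2\|\overline V\|_{L^1(0,1)}$. By tightness, and since $|V^n-S_nV|\le1/n+(S_n\overline V-n)^+$, we obtain
\begin{equation}\label{Vapprox}
\lim_{j\to\infty}\sup_n\bE^n|S_jV-V|=0,\qquad\lim_{n\to\infty}\bE^n|V^n-V|=0 .
\end{equation}

\emph{Step 3. Strong convergence of $m^n$.} Let $\pi^n_{t,x}$ be the conditional law of $V^n$ given $(t,X_t)=(t,x)$ under $\bP^n$. Then $[\pi^n]=m^n$ and $\widehat\pi^n(g)=\bE^n[g(V^n)Z^n\,|\,t,X_t]$. Condition \eqref{tight} follows from \eqref{uiV}.

Fix $g\in C_c(0,\infty)$ with $|g|\le1$, and set $g(0)=0$. For $j\ge1$ choose Borel functions $r^n_j,z^n_j:Q\to[-1,1]$ with
\[
r^n_j(t,X_t)=\bE^n[g(S_jV)\,|\,t,X_t],\qquad z^n_j(t,X_t)=\bE^n[g(S_jV)Z^n\,|\,t,X_t].
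\]
On $J=(k/j,(k+1)/j)$ the process $g(S_jV)$ is equal to a bounded $\mathcal G_{k/j}$-measurable random variable. So for $\varphi\in C_c^\infty(J\times\R^d)$, It\^o's formula gives
\[
\bE^n\Big[g(S_jV)\Big(\partial_t\varphi(t,X_t)+\frac12Z^n\,(a:\nabla^2\varphi)(t,X_t)\Big)\Big]=0 .
\]
This says that $\partial_t(r^n_j\varrho)=\tr(\frac12\nabla^2(z^n_j\lambda))$ in $J\times\R^d$. We apply Lemma~\ref{lem product} on each of the $j$ intervals, with $(\varrho^n,\lambda^n)=(\varrho,\lambda)$. It shows that $(r_j^n)_n$ and $(z_j^n)_n$ are uncorrelated on $D$. Moreover,
\[
\int\big(|\pi^n(g)-r^n_j|+|\widehat\pi^n(g)-z^n_j|\big)\,d\varrho\le\bE^n\big[(1+Z^n)\,|g(V^n)-g(S_jV)|\big].
\]
By \eqref{Vapprox}, the uniform continuity of $g$ and \eqref{uiZ} with $w=1$, the upper limit in $n$ of the right-hand side tends to $0$ as $j\to\infty$. By Remark~\ref{rem approx}, $(\pi^n(g))$ and $(\widehat\pi^n(g))$ are uncorrelated on $D$. Theorem~\ref{thm compact} now shows that a subsequence of $m^n=[\pi^n]$ converges a.e.\ on $D$.

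To identify the limit, let $\bP=dt\otimes\PP$, and let $m:Q\to(0,\infty)$ be Borel with $m(t,X_t)=\bE[V\,|\,t,X_t]$. For bounded continuous $\varphi$, \eqref{Vapprox} and \eqref{stable} give
\[
\int\varphi\,m^n\,d\varrho=\bE^n[\varphi(t,X_t)V^n]\longrightarrow\bE[\varphi(t,X_t)V]=\int\varphi\,m\,d\varrho .
\]
By uniform integrability, $m^n\to m$ weakly in $L^1(\varrho)$. Hence $m^n\to m$ a.e.\ on $D$. Since $\sigma=0$ outside $D$,
\begin{equation}\label{ellconv}
\ell^n:=\frac{\sigma}{\sqrt{m^n}}\longrightarrow\ell:=\frac{\sigma}{\sqrt m}\qquad\varrho\text{-a.e.\ in }Q .
\end{equation}

\emph{Step 4. The limit equation.} Put $G^n_t=\sqrt{V^n_t}\,\ell^n(t,X_t)$. We allow $n=\infty$, with $\PP^\infty=\PP$, $V^\infty=V$ and $\ell^\infty=\ell$. For a progressively measurable matrix process $H$ let $\|H\|_n^2=\bE^n[|H|^2/(1+|X|^2)]$. Stopping $X$ when it leaves $B_R$ and using It\^o's isometry, we get
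\begin{equation}\label{isometry}
\EE^n\Big[1\wedge\Big|\int_0^tH\,dW\Big|\Big]\le\PP^n\Big(\sup_s|X_s|\ge R\Big)+\sqrt{1+R^2}\,\|H\|_n .
\end{equation}

We claim that for each $\eps>0$ there are $M$, $j$ and a continuous compactly supported matrix function $c$ such that the process
\[
H_t=\sqrt{M\wedge S_jV_t}\;c\Big(\frac kj,X_{k/j}\Big),\qquad t\in\Big(\frac kj,\frac{k+1}j\Big],
\]
satisfies $\|G^n-H\|_n\le\eps$ for all large $n$ and for $n=\infty$.

Let $T_M$ be the radial projection onto the ball of radius $M$ in $\R^{d\times d}$. The difference between $G^n$ and $\sqrt{M\wedge V^n}\,T_M\ell^n(t,X_t)$ has norm at most $|G^n|$. It vanishes outside the set $\{V^n>M\}\cup\{|\ell^n(t,X_t)|>M\}$, whose $\bP^n$-measure tends to $0$ uniformly in $n$, by \eqref{uiV} and \eqref{mlow}. The variables $|G^n|^2/(1+|X|^2)$, $n\le\infty$, are uniformly integrable, by \eqref{uiZ} and because $\|G^\infty\|_\infty^2=\int\tr a\,(1+|x|^2)^{-1}d\varrho$. So we can fix $M$ such that this difference has norm $\|\cdot\|_n$ at most $\eps/2$ for all $n\le\infty$.

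Now both terms of the product are bounded. By \eqref{ellconv}, $T_M\ell^n\to T_M\ell$ in $L^2(\varrho)$, and we choose $c$ close to $T_M\ell$ in $L^2(\varrho)$. Finally we take $j$ large. By \eqref{Vapprox}, and by dominated convergence for $n=\infty$, replacing $V^n$ by $S_jV$ causes an arbitrarily small error. By tightness, so does replacing $c(t,X_t)$ by $c(k/j,X_{k/j})$. This proves the claim.

Fix $t$. The integral $\int_0^tH\,dW$ is a finite sum, so $\Psi=1\wedge|X_t-\xi-\int_0^tH\,dW|$ is continuous in $\mathrm x$, and \eqref{stable} applies to it. For finite $n$ we have $\Psi=1\wedge|\int_0^t(G^n-H)\,dW|$ under $\PP^n$. We use \eqref{isometry} for $G^n-H$, let $n\to\infty$, and then use \eqref{isometry} for $G^\infty-H$. The result is
\[
\EE\Big[1\wedge\Big|X_t-\xi-\int_0^tG^\infty\,dW\Big|\Big]\le2\sup_{n\le\infty}\PP^n\Big(\sup_s|X_s|\ge R\Big)+2\eps\sqrt{1+R^2}.
\]
Let $\eps\to0$ and then $R\to\infty$. By \eqref{supX}, $X_t=\xi+\int_0^tG^\infty\,dW$ almost surely. Thus $\PP$ is a weak solution of \eqref{LSV}.
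\end{proof}

In dimension one, Theorem~\ref{thm main} extends the mimicking theorem, which is the case $V=1$, to every factor.

\begin{cor}\label{cor mimic}
Let $d=1$. Let $Y$ be a continuous local martingale, on any probability space, with $Y_0$ distributed as $\xi$, $d\langle Y\rangle_t=\beta_t\,dt$ and $\EE\int_0^1\beta_t(1+Y_t^2)^{-1}dt<+\infty$. For each factor $V$ there are a Borel function $\ell\ge0$ and an extension under which
\[
dX_t=\sqrt{V_t}\,\ell(t,X_t)\,dW_t,\qquad X_0=\xi,
\]
and $X_t$ has the law of $Y_t$ for all $t\in[0,1]$.
\end{cor}

\begin{proof}
Let $\varrho_t$ be the law of $Y_t$ and $a(t,x)=\EE[\beta_t\,|\,Y_t=x]$. It\^o's formula gives \ref{H1}, and \ref{H2} is automatic. Apply Theorem~\ref{thm main} and put $\ell=\sqrt{a/m}$.
\end{proof}

\subsection{Examples}

Let $d=1$. Suppose that the measures $\varrho_t$ are concentrated on $[0,\infty)$ and have the same finite mean, and let $C(t,x)=\int(y-x)^+d\varrho_t(y)$ be the call prices. Assume that Dupire's equation $\partial_tC=\frac12a\,\partial_{xx}C$ holds as an equality of Radon measures on $Q$, for some Borel $a\ge0$. Differentiating twice in $x$ gives \eqref{FPE}. The $x$-marginal of $a\varrho$ has the bounded density $2(C(1,\cdot)-C(0,\cdot))$, so \ref{H1} holds. The process $X$ of Theorem~\ref{thm main} is a nonnegative local martingale with constant mean, and hence a martingale. Thus \emph{every such surface is calibrated by a martingale with any given factor}. The following are factors.
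\begin{enumerate}[label=(\roman*)]
\item The Heston process $dV_t=\kappa(\theta-V_t)\,dt+\gamma\sqrt{V_t}\,dW'_t$, with arbitrary $\kappa,\theta,\gamma,V_0>0$ and any correlation in $[-1,1]$ between $W'$ and $W$. The Feller condition is not needed, since $V$ vanishes only on a $dt\otimes\PP_0$-null set, where it can be redefined.
\item The exponential of a continuous adapted Gaussian process. This covers the Bergomi and rough Bergomi models, for every volatility of volatility and every Hurst index.
\item A Markov chain with finitely many positive values, as in \cite{JZ}, now with no condition on these values.
\item A path-dependent volatility in the sense of \cite{Guy}, such as $V_t=v(t,X_t,\max_{s\le t}X_s,\int_0^tX_s\,ds)$, where $v$ is continuous and lies between two positive constants.
\end{enumerate}
Several assets with correlated noises, each with its own factor and its own surface, are calibrated simultaneously by taking the product of the corresponding kernels $K(\omega,\cdot)$.

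\section{Optimal transport with a prescribed factor}\label{sec transport}

Let $\mu,\nu$ be probability measures on $\R^d$ with finite second moments, and let $\xi\sim\mu$. Let $f:S_d\to[0,+\infty]$ be convex, lower semicontinuous and positively $1$-homogeneous, with $f(0)=0$. We assume the ellipticity condition
\begin{equation}\label{elliptic}
\{0\}\ne\dom(f)\subset S_d^{++}\cup\{0\}.
\end{equation}
By \cite[Proposition~3.2 and Theorem~3.6]{Bul}, the minimal cost of a measure-valued solution of \eqref{FPE} from $\mu$ to $\nu$ is
\begin{equation}\label{static}
F(\mu,\nu)=\inf\Big\{\int_{\R^d}f\Big(\frac{d\Lambda}{d|\Lambda|}\Big)\,d|\Lambda|\ \Big|\ \tr\Big(\frac12\nabla^2\Lambda\Big)=\nu-\mu\Big\},
\end{equation}
and the infimum is attained when it is finite. Here $\Lambda$ is a finite $S_d^+$-valued measure on $\R^d$, and the equation is tested against $C^2$ functions with bounded Hessian.

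Given a factor $V$, a \emph{$V$-transport} from $\mu$ to $\nu$ is a Borel map $\ell:Q\to\R^{d\times d}$ together with an extension under which $X$ is a square integrable martingale and
\[
dX_t=\sqrt{V_t}\,\ell(t,X_t)\,dW_t,\qquad X_0=\xi,\qquad X_1\sim\nu .
\]
Its cost is $\EE\int_0^1V_tf(\ell\ell^{\mathrm T}(t,X_t))\,dt$.

\begin{theorem}\label{thm transport}
Let \eqref{elliptic} hold and let $V$ be a factor. Every $V$-transport from $\mu$ to $\nu$ has cost at least $F(\mu,\nu)$. If $F(\mu,\nu)<+\infty$, then there is a $V$-transport with cost $F(\mu,\nu)$.
\end{theorem}

\begin{proof}
Given a $V$-transport, put $\Lambda(B)=\EE\int_0^1\one_B(X_t)\,d\langle X\rangle_t$. By It\^o's formula, $\Lambda$ is admissible in \eqref{static}. By Jensen's inequality and the homogeneity of $f$, its cost is at most the cost of the transport.

Now let $F(\mu,\nu)<+\infty$, and let $\Lambda=A|\Lambda|$ be a minimizer in \eqref{static}. We may assume that $A(x)\in\dom(f)$ for all $x$. We first represent $\Lambda$ by a continuous martingale, with a restarting argument of the kind used for occupation measures in stochastic control (compare \cite{KS}).

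The curve $\widetilde\varrho_t=(1-t)\mu+t\nu+|\Lambda|$ has constant mass and solves \eqref{FPE} with $\lambda=\Lambda(dx)\,dt$. The density of $\lambda$ with respect to $\widetilde\varrho$ is $\theta(t,x)A(x)$ for some Borel $\theta$ with $0\le\theta\le1$. We apply Theorem~\ref{thm super} to the normalized curve and condition on the initial point. For $(\mu+|\Lambda|)$-a.e.\ $y$, this gives the law of a martingale on $[0,1]$ which starts at $y$ and has diffusion matrix $\theta A$. We call it a run from $y$. Runs with initial distribution $\mu+|\Lambda|$ have distribution $\widetilde\varrho_t$ at time $t$.

Start a run from a point with law $\mu$. At its endpoint $y$, stop with probability $\frac{d\nu}{d(\nu+|\Lambda|)}(y)$. Otherwise start a new run from $y$, and repeat. Let $\mu_k$ be the sub-probability law of the starting point of run number $k$, with $\mu_0=\mu$. Suppose that $\mu_0+\dots+\mu_k\le\mu+|\Lambda|$. Then the laws of the endpoints of these runs add up to at most $\nu+|\Lambda|$, and so $\mu_1+\dots+\mu_{k+1}\le|\Lambda|$. By induction,
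\[
\sum_{k\ge0}\mu_k\le\mu+|\Lambda| .
\]
Hence the number of runs has finite expectation. The law of the final point is at most $\nu$, so it is equal to $\nu$.

Perform run number $k$ during the time interval $[1-2^{-k},1-2^{-k-1}]$, and keep the process constant after it stops. We obtain a continuous square integrable martingale $Y$ from $\mu$ to $\nu$ with $d\langle Y\rangle_t=\beta_tA(Y_t)\,dt$, where $\beta\ge0$ and
\[
\EE\int_0^1\beta_t\,\varphi(Y_t)\,dt\le\int\theta\varphi\,d\widetilde\varrho=\int\varphi\,d|\Lambda|\qquad\text{for all Borel }\varphi\ge0 .
\]
Let $\varrho_t$ be the law of $Y_t$, $a(t,x)=\EE[\beta_t\,|\,Y_t=x]\,A(x)$ and $\sigma=a^{1/2}$. Then $\int|a|\,d\varrho<+\infty$ and $\int f(a)\,d\varrho\le F(\mu,\nu)$. Assumption \ref{H1} holds by It\^o's formula, and \ref{H2} holds by \eqref{elliptic}. Theorem~\ref{thm main} gives a weak solution of \eqref{LSV}. It satisfies $\EE[\tr\langle X\rangle_1]=\int\tr a\,d\varrho<+\infty$, so it is a $V$-transport with $\ell=\sigma/\sqrt m$. By homogeneity its cost is
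\[
\EE\int_0^1\frac{V_t}{m(t,X_t)}\,f(a(t,X_t))\,dt=\int f(a)\,d\varrho\le F(\mu,\nu).\qedhere
\]
\end{proof}

\begin{rem}\label{rem Strassen}
Let $f(sI_d)=s$ for $s\ge0$ and $f=+\infty$ elsewhere. By \cite[Section~4.1, Example~(i)]{Bul}, $F(\mu,\nu)$ is finite exactly when $\int u\,d\mu\le\int u\,d\nu$ for all subharmonic $u\in C^2(\R^d)$ with bounded Hessian. So, for each factor $V$, this order is necessary and sufficient for the existence of a $V$-transport with a scalar function $\ell$. In particular, for $d=1$, any two measures in convex order with finite second moments are joined by a local stochastic volatility martingale with the given factor.
\end{rem}

\begin{rem}
Two questions are left open. The first is uniqueness in law for \eqref{LSV} when $\sigma$ is regular. The second is existence for $d\ge2$ when the rank of $a$ lies strictly between $0$ and $d$. This case occurs for martingale transports confined to lower-dimensional convex sets \cite{DT}. Our proof does not cover it, because \eqref{weighted} does not control oscillations in the directions of the kernel of $a$.
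\end{rem}

\end{document}
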